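\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.8cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\W}{\mathcal W}
\newcommand{\X}{\mathcal X}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Singular values in a random subspace]{Singular values in a random subspace of a tensor product of two large spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be a random subspace of $\C^k\otimes\C^n$ of dimension $N\sim tkn$. Belinschi, Collins and Nechita found the singular values of all unit vectors of $V$ for fixed $k$. We solve this problem when $k/n\to c>0$. The set of singular value distributions converges almost surely to a compact set $K_{c,t}$, defined by inequalities that involve only rectangular free convolution and the Wasserstein distance.

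It follows that almost maximally entangled vectors appear at $N\sim k^2/2$. We also obtain exact variational formulas for the minimum R\'enyi entropies of order $p<1$ and for the threshold of uniform low-rank recovery by nuclear norm minimization. The proof combines free probability with a Parisi-type formula for random linear equations on a group orbit.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{BCN}, Belinschi, Collins and Nechita determined which sequences occur as singular values of unit vectors in a random subspace of $\C^k\otimes\C^n$ of relative dimension $t$, when $k$ is fixed and $n\to\infty$. Their answer, a convex body described by free probability, led to exact results on the non-additivity of output entropies; see \cite{BCN2} and the recent account in \cite{LLNW}.

The same question for two factors of comparable size lies behind generic entanglement \cite{HLW}, Dvoretzky's theorem for Schatten classes \cite{ASW} and the recovery of low-rank matrices \cite{RXH,OH}. The estimates in those works come from concentration of measure or Gaussian comparison, and they do not identify the set of singular values. The argument of \cite{BCN} does not extend either. It optimizes over a net of the unitary group $\mathcal U(k)$. When $k$ is proportional to $n$, this net has size exponential in $kn$, and the optimization becomes a spin glass problem.

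This paper answers the question in the proportional regime. For a unit vector $x$ with Schmidt coefficients $\lambda_i(x)$, let $\mu_x$ be the empirical distribution of the numbers $\sqrt{k\lambda_i(x)}$. We state the main result informally here; the precise version is Theorem \ref{thm:main}.

\begin{theorem}
Let $k/n\to c\in(0,1]$, and let $V_n\subset\C^k\otimes\C^n$ be a random subspace of dimension $N\sim tkn$, with $t\in(0,1)$. There is an explicit compact set $K_{c,t}$ of probability measures such that, almost surely,
\[
\{\mu_x: x\in V_n,\ |x|=1\}\longrightarrow K_{c,t}.
\]
Moreover, any sequence of Schmidt vectors whose distributions converge to a point of $K_{c,t}$ is realized in $V_n$, up to an error $o(1)$ in $\ell^1$.
\end{theorem}

Equivalently, the theorem describes the spectra of all matrices in a random linear space of $k\times n$ matrices. It therefore gives the limiting extrema over $V_n$ of every continuous function of $\mu_x$. Two examples, the minimum R\'enyi entropies and the threshold for uniform nuclear norm recovery, are in Corollary \ref{cor:appl}. The inequalities that define $K_{c,t}$ are variational, and we cannot evaluate them in closed form in general. We can do so for flat spectra (Theorem \ref{thm:flat}), with the following consequence.

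\begin{theorem}
Almost surely, the distance from $V_n$ to the set of maximally entangled vectors tends to zero if $t\ge c/2$, and stays bounded away from zero if $t<c/2$.
\end{theorem}

The vectors with given singular values form an orbit of $\mathcal U(k)\times\mathcal U(n)$, so we have to decide when a random subspace comes close to an orbit. Gordon's theorem \cite{Go} gives a necessary condition in terms of the Gaussian width. That condition is sharp for convex cones \cite{ALMT}, but not for orbits. Our main tool, Theorem \ref{thm:orbit}, replaces it by a necessary and sufficient family of conditions.

This tool belongs to the theory of the Parisi formula \cite{Gu,Ta,Pa}. Hierarchical refinements of Gordon's method were proposed by Stojnic \cite{St}. Parisi-type formulas have recently been proved for perceptrons and for non-convex models on spheres or product spaces \cite{OAI,CM1,CM2}, and \cite{HSS} treats the algorithmic side of projection pursuit. An orbit of matrices is neither a sphere nor a product, and we know of no published formula that covers it, so we give a complete proof. We borrow Guerra's interpolation \cite{Gu}, the control representation and convexity argument of Auffinger and Chen \cite{AC} in the martingale form of Mourrat \cite{Mo}, and the Ghirlanda--Guerra method of deducing overlap identities from concentration of the energy (see \cite{Pa}). The cavity method, which needs a product structure, is replaced by a log-concavity argument.

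Section \ref{sec:setup} fixes the model. Section \ref{sec:free} defines the functionals that describe $K_{c,t}$ and obtains them as limits of matrix functionals. Section \ref{sec:orbit} proves the criterion for general orbits. The main theorem is proved in Section \ref{sec:main}, and Section \ref{sec:prop} studies the limiting set.

\section{Setup and notations}\label{sec:setup}

\subsection{Singular values and their distributions}

We identify $\C^k\otimes\C^n$, $k\le n$, with the space of $k\times n$ matrices. We write $|x|$ for the Hilbert--Schmidt norm and $x\cdot y=\operatorname{Re}\langle x,y\rangle$. Let $\lambda_1(x)\ge\dots\ge\lambda_k(x)$ be the eigenvalues of $xx^*$, and put
\[
\mu_x=\frac1k\sum_{i=1}^k\delta_{\sqrt{k\lambda_i(x)}}.
\]
The second moment of $\mu_x$ is $m_2(\mu_x)=|x|^2$. Let $\mathcal M$ be the set of probability measures on $\R_+$ with $m_2\le1$. It is compact and metrizable in the weak topology. If $\mu$ is a limit of distributions of unit vectors, then $1-m_2(\mu)$ is the weight carried by $o(k)$ large Schmidt coefficients.

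Let $\mu^\downarrow$ be the non-increasing quantile function of $\mu$ on $[0,1]$. Set
\[
\langle\mu,\mu'\rangle=\int_0^1\mu^\downarrow\mu'^\downarrow,\qquad d_2(\mu,\mu')=\|\mu^\downarrow-\mu'^\downarrow\|_2,
\]
so that $d_2$ is the Wasserstein distance. Let $O_x$ be the orbit of $x$ under $\mathcal U(k)\times\mathcal U(n)$. The inequalities of von Neumann and Mirsky say that
\begin{equation}\label{eq:mirsky}
\max_{y\in O_x}z\cdot y=\langle\mu_z,\mu_x\rangle,\qquad \dist(z,O_x)=d_2(\mu_z,\mu_x).
\end{equation}

\subsection{Random subspaces}

We assume that $k/n\to c\in(0,1]$, and that $V_n$ is uniformly distributed on the Grassmannian of subspaces of dimension $N\sim tkn$. Throughout,
\[
M=kn,\qquad\alpha=1-t\in(0,1).
\]
The subspace $V_n$ has the law of the kernel of an $(M-N)\times M$ standard complex Gaussian matrix.

We denote by $(W_q)_{0\le q\le1}$ a Brownian motion in $\C^M$, normalized by $\E|W_q|^2=q$, and by $(\F_q)$ its filtration.

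\section{Free convolution and a family of functionals}\label{sec:free}

\subsection{The rectangular heat flow}

Suppose that $A_n$ are deterministic $k\times n$ matrices with $\mu_{A_n}\to\mu$ in $d_2$. Then $\mu_{A_n+\sqrt vW_1}$ converges in $d_2$, in probability, to a measure $\mathsf H_v\mu$ that depends only on $\mu$, $v$ and $c$ \cite{DS,BG}. It is the rectangular free convolution of $\mu$ with $\mathsf H_v\delta_0$, the Marchenko--Pastur law of singular values with second moment $v$. One has $m_2(\mathsf H_v\mu)=m_2(\mu)+v$.

\subsection{The functionals $\Phi_\kappa$: definition}

Let $\W$ be the set of continuous functions $\kappa:[0,1]\to(0,\infty)$ such that $1/\kappa$ is concave and non-increasing. We call them \emph{weights}.

\begin{definition}\label{def:Phi}
Let $\kappa\in\W$, $L\ge1$ and $\kappa_l=\kappa(l/L)$. For $\mu\in\mathcal M$, put
\[
\Phi^L_\kappa(\mu)=\sup_{\mu_0,\dots,\mu_{L-1}}\Big\{2\langle\mu_L^-,\mu\rangle-\sum_{l=0}^{L-1}\frac{d_2(\mu_l^-,\mu_l)^2}{\kappa_{l+1}-\kappa_l}\Big\},
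\]
where
\[
\mu_0^-=\delta_0,\qquad \mu_{l+1}^-=\mathsf H_{\kappa_{l+1}^2/(\alpha L)}\,\mu_l.
\]
The $\mu_l$ range over probability measures on $\R_+$ with finite second moment, and $\mu_l=\mu_l^-$ is imposed if $\kappa_{l+1}=\kappa_l$. We set $\Phi_\kappa(\mu)=\lim_{L\to\infty}\Phi_\kappa^L(\mu)$.
\end{definition}

Thus free heat flow alternates with displacements of the spectrum, and the displacements are paid for in Wasserstein distance. The existence of the limit is part of Proposition \ref{prop:limit}.

The finite-dimensional counterpart is as follows. For a compact subset $T$ of the unit ball of $\C^M$, put
\begin{equation}\label{eq:PhiT}
\Phi_\kappa(T)=\sup_x\E\Big[\frac2{\sqrt\alpha}\Big(\int_0^1\kappa\,dW\Big)\cdot x+\int_0^1|x_q|^2\,d\kappa(q)\Big].
\end{equation}
Here $x$ ranges over $T$-valued $\F_1$-measurable random variables, and $x_q=\E[x|\F_q]$. Note that $q\mapsto\E|x_q|^2$ is non-decreasing. It follows that $\Phi_\kappa(T)$ is Lipschitz in $\kappa$ for the uniform norm and in $T$ for the Hausdorff distance, with constants independent of $M$. It is also positively homogeneous in $\kappa$.

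\subsection{Convergence of the matrix functionals}

\begin{proposition}\label{prop:limit}
The limit in Definition \ref{def:Phi} exists. If $x_n$ are unit vectors and $\mu_{x_n}\to\mu$ weakly, then for every $\kappa\in\W$,
\[
\Phi_\kappa(O_{x_n})\longrightarrow\Phi_\kappa(\mu)+(1-m_2(\mu))\,(\kappa(1)-\kappa(0)).
\]
\end{proposition}

\begin{proof}
\textbf{Step I: discretization.} Define $\Phi^L_\kappa(T)$ by making two replacements in \eqref{eq:PhiT} on each interval $(l/L,(l+1)/L]$: the integrand $\kappa$ becomes $\kappa_{l+1}$, and $x_q$ becomes $x_{l/L}$. By the It\^o isometry and the monotonicity of $\E|x_q|^2$,
\begin{equation}\label{eq:disc}
|\Phi_\kappa(T)-\Phi^L_\kappa(T)|\le(1+2/\sqrt\alpha)\max_l(\kappa_{l+1}-\kappa_l).
\end{equation}
Use the identity $b|y|^2=\sup_Z(2Z\cdot y-|Z|^2/b)$, with $Z$ measurable with respect to $\F_{l/L}$. Dynamic programming then gives $\Phi_\kappa^L(T)=U_0(0)$, where $U_L(B)=2\max_{y\in T}B\cdot y$ and
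\[
U_l(B)=\max_Z\Big\{\E\,U_{l+1}\big(B+Z+\alpha^{-1/2}\kappa_{l+1}W_{1/L}\big)-\frac{|Z|^2}{\kappa_{l+1}-\kappa_l}\Big\}.
\]
Each $U_l$ is convex with subgradients in $2\conv T$. Hence it is $2$-Lipschitz, and every maximizer $Z$ lies in $(\kappa_{l+1}-\kappa_l)\conv T$.

\textbf{Step II: bounded spectra.} Let $T=O_{y_n}$, where $|y_n|\le1$, $\|y_n\|_{op}\le R/\sqrt k$ and $\mu_{y_n}\to\mu$. Define functions of measures by $\bar U_L(\eta)=2\langle\eta,\mu\rangle$ and
\[
\bar U_l(\eta)=\sup_{\eta'}\Big\{\bar U_{l+1}\big(\mathsf H_{\kappa_{l+1}^2/(\alpha L)}\eta'\big)-\frac{d_2(\eta,\eta')^2}{\kappa_{l+1}-\kappa_l}\Big\},
\]
so that $\bar U_0(\delta_0)=\Phi^L_\kappa(\mu)$. We claim that $U_l(B_n)\to\bar U_l(\eta)$ whenever $\mu_{B_n}\to\eta$ in $d_2$. For $l=L$ this is \eqref{eq:mirsky}. Assume it for $l+1$.

Given $\eta'$, we can change the singular values of $B_n$ so that $\mu_{B_n+Z_n}\to\eta'$ and $|Z_n|\to d_2(\eta,\eta')$. This gives the lower bound. Conversely, a maximizer satisfies $\|Z_n\|_{op}\le R\kappa(1)/\sqrt k$. So along a subsequence $\mu_{B_n+Z_n}$ converges in $d_2$ to some $\eta'$, and $\liminf|Z_n|\ge d_2(\eta,\eta')$ by \eqref{eq:mirsky}. This gives the upper bound. In both cases the expectations converge because $U_{l+1}$ is Lipschitz. The claim follows.

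By \eqref{eq:disc}, $\Phi_\kappa(\mu)$ exists for compactly supported $\mu$, and $\Phi_\kappa(O_{y_n})\to\Phi_\kappa(\mu)$.

In Definition \ref{def:Phi}, put $A=\sum_ld_2(\mu_l^-,\mu_l)$. The penalty is at least $A^2/\kappa(1)$, while $m_2(\mu_L^-)^{1/2}\le A+\kappa(1)/\sqrt\alpha$. The supremum is non-negative, so it may be restricted to sequences with $m_2(\mu_L^-)$ bounded. Hence $\Phi^L_\kappa$ is $d_2$-Lipschitz uniformly in $L$. The limit therefore exists on all of $\mathcal M$, and is $d_2$-Lipschitz.

\textbf{Step III: large singular values.} Let $\theta=1-m_2(\mu)$. Fix a large continuity point $R$ of $\mu$, and let $R_n\to\infty$ slowly. Delete the singular values of $x_n$ with $R<\sqrt{k\lambda_i}\le R_n$. In the limit, this moves $x_n$ by $(\int_{s>R}s^2d\mu)^{1/2}$, which is small for large $R$.

Let $T$ be the orbit of what remains. Its elements split as $x'+x''$, where $x'$ lies in an orbit $T'$ as in Step II, and $x''$ has rank $j=o(k)$ and $|x''|^2\to\theta$. The trace norm of $x''$ is $o(\sqrt k)$, whereas $x'$ and $\int\kappa\,dW$ have operator norm $O(1/\sqrt k)$, the latter in mean. So the terms of \eqref{eq:PhiT} that pair $x''$ with $x'$ or with $W$ are $o(1)$, and
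\[
\Phi_\kappa(T)\le\Phi_\kappa(T')+\theta(\kappa(1)-\kappa(0))+o(1).
\]
For the reverse inequality, add to a $T'$-valued variable $x'$ a fixed $x''$ supported in the upper left $j\times j$ corner. Deleting $j$ rows and columns of $x'$ changes it by $o(1)$, so $x'+x''$ is within $o(1)$ of $T$. Apply Step II to $T'$ and let $R\to\infty$.
\end{proof}

\section{The distance from a random subspace to an orbit}\label{sec:orbit}

The tensor structure plays no role in this section. For $T$ in the unit sphere of $\C^M$, put
\[
\Delta_T(\kappa)=\kappa(1)+\int_0^1\kappa-\Phi_\kappa(T).
\]

\begin{theorem}\label{thm:orbit}
Let $T_M$ be an orbit, in the unit sphere of $\C^M$, of a compact group of real-linear isometries. Let $V_M$ be a uniformly random subspace of codimension $\sim\alpha M$. Assume that $\Delta_{T_M}(\kappa)\to\Delta(\kappa)$ for every $\kappa\in\W$.

If $\Delta\le0$ on $\W$, then $\E\dist(V_M,T_M)\to0$. Otherwise $\liminf\E\dist(V_M,T_M)>0$.
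\end{theorem}

We work at an inverse temperature $\beta\ge2$, which is fixed until Section \ref{sub:zero}. Constants $C$ may depend on $\alpha$ and $\beta$, and $o(1)$ refers to $M\to\infty$.

A \emph{prior} is a finite non-zero measure $\nu$ on the unit sphere, with total mass $|\nu|$. For $0\le a\le\alpha$, let $G_a$ be a standard complex Gaussian matrix with $\lfloor aM\rfloor$ rows, and put
\[
F_a(\nu)=\frac1M\,\E\log\int e^{-\beta|G_ax|^2}d\nu(x).
\]
By Jensen's inequality, a new row $g$ lowers the logarithm by an amount between $0$ and $\beta$ times the Gibbs average of $|\langle g,x\rangle|^2$. So $F_a(\nu)=M^{-1}\log|\nu|+O(a)$. By the Efron--Stein inequality, the logarithm has variance $O(M)$.

We shall compute $F_\alpha$ by absorbing the rows into the prior in small batches. After each batch the prior is cut into pieces on which a linear comparison model is smooth.

\subsection{Reminders on cascades}

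Let $D=\lceil\log M\rceil$, $u_l=l/D$ and $m_l=l/(D+1)$. Let $dm$ be the uniform probability measure on $\{u_0,\dots,u_D\}$, and $m(u)=dm([0,u))$. For a function $f(x,W)$, define $\X_\nu(f)=X_{u_0}$ by the recursion
\[
X_{u_D}=\log\int e^{f}d\nu,\qquad X_{u_{l-1}}=\frac1{m_l}\log\E\big[e^{m_lX_{u_l}}\,\big|\,\F_{u_{l-1}}\big].
\]
For $\sigma\in L^2[0,1]$, put
\[
B_u=2M\int_0^u\sigma\,dW,\qquad H_\sigma(x)=B_1\cdot x,\qquad\Psi_\nu(\sigma)=\frac1M\X_\nu(H_\sigma).
\]
With $X$ computed from $f=H_\sigma$, let $Q$ be the law of $(W,x)$ with density
\begin{equation}\label{eq:Q}
\exp\Big(H_\sigma(x)-\int X_u\,dm(u)\Big)
\end{equation}
with respect to the product of Wiener measure and $\nu$. Since $1/(D+1)\le m_l\le1$, induction over the levels gives
\begin{gather}
\E_Qf\le\X_\nu(H_\sigma+f)-\X_\nu(H_\sigma)\le\log\E_Qe^f,\label{eq:jensen}\\
\X_\nu\Big(\log\sum_{i\le j}e^{f_i}\Big)\le\max_i\X_\nu(f_i)+(D+1)^2\log j.\label{eq:union}
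\end{gather}
Also $0\le\Psi_\nu(\sigma)-M^{-1}\log|\nu|\le\|\sigma\|_2^2$. We use three standard representations.

\smallskip
(I) \emph{Ruelle cascades} \cite[Chapter 2]{Pa}. There are random weights $w_v$ on the leaves $v$ of a tree of depth $D$, and tree-indexed copies $W^v$ of $W$, such that
\[
\X_\nu(f)=\E\log\sum_vw_v\int e^{f(x,W^v)}d\nu.
\]
Let $\langle\cdot\rangle$ denote the Gibbs measure on $(x,v)$ for $f=H_\sigma$. Its $v$-marginal is again the cascade, after relabelling. The time $u$ at which two samples separate has law $dm$. Given $u$, the two samples are copies of $Q$ that are conditionally independent given $\F_u$.

\smallskip
(II) \emph{The Parisi equation} \cite{AC}. We have $X_{u_l}=X(u_l,B_{u_l})$, where $X(u,\cdot)$ is convex and
\[
\partial_uX+M\sigma^2\big(\operatorname{Tr}\nabla^2X+m|\nabla X|^2\big)=0.
\]
The process $\tilde W_u=W_u-\int_0^um\sigma\nabla X$ is a Brownian motion under $Q$. Let $x_u$ and $C_u$ be the mean and the real covariance matrix of $x$ given $\F_u$ under $Q$. Put $\Gamma_u=|x_u|^2$ and $A_u=\nabla^2X(u,B_u)$. Differentiating the equation and applying It\^o's formula gives $x_u=\nabla X(u,B_u)$ and
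\begin{equation}\label{eq:ito}
dx_u=2M\sigma A_u\,d\tilde W_u,\qquad A_u=\E_Q\Big[C_1+\int_u^1m\,d[x,x]\,\Big|\,\F_u\Big]\ge m(u)C_u.
\end{equation}
Take traces, and let $\varphi$ be bounded and $\F_u$-measurable. For $h$ supported in $[u,1]$, we get
\begin{equation}\label{eq:ibp}
\frac1M\E_Q[\varphi H_h(x)]=2\int h(w)\sigma(w)\,\E_Q\Big[\varphi\Big(1-\int_{[w,1]}\Gamma\,dm\Big)\Big]dw.
\end{equation}
For $\varphi=1$, this is the derivative of the convex function $\Psi_\nu$ at $\sigma$ in the direction $h$. In particular, $\Psi_\nu$ is locally Lipschitz, uniformly in $\nu$ and $M$.

\smallskip
(III) \emph{Stochastic control.} The formula of \cite{BD,AC}, combined with the Gibbs variational principle, reads
\begin{equation}\label{eq:control}
\Psi_\nu(\sigma)=\sup_\pi\E\Big[2\Big(\int\sigma\,dW\Big)\cdot\bar\pi+\int_0^1m\sigma^2\big|\E[\bar\pi|\F_u]\big|^2du-\frac{\mathrm{KL}(\pi|\nu)}M\Big].
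\end{equation}
The supremum is over $\F_1$-measurable probability measures $\pi$ on the sphere, and $\bar\pi$ is the barycenter of $\pi$.

\subsection{Pure priors}

A sequence of priors $\nu_M$ is \emph{pure} if $M^{-1}\log|\nu_M|$ is bounded and, for all $\sigma,h\in L^2$,
\[
\limsup_M\big[\Psi_{\nu_M}(\sigma+h)+\Psi_{\nu_M}(\sigma-h)-2\Psi_{\nu_M}(\sigma)\big]\le2\|h\|_2^2.
\]
Along a subsequence, $\Psi_{\nu_M}$ then converges uniformly on compact sets to a convex function $\Psi$. This function is differentiable, its gradient is Lipschitz, and
\begin{equation}\label{eq:smooth}
0\le\Psi(\sigma+h)-\Psi(\sigma)-\Psi'(\sigma)h\le2\|h\|_2^2.
\end{equation}
We call such a $\Psi$ a \emph{pure limit}. By \eqref{eq:ibp} and Helly's theorem, to each $\sigma>0$ corresponds a non-decreasing function $r:[0,1]\to[0,1]$ with
\begin{equation}\label{eq:r}
\Psi'(\sigma)h=2\int_0^1h(w)\sigma(w)\Big(1-\int_w^1r\Big)dw.
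\end{equation}
We call $r$ the \emph{overlap profile} at $\sigma$.

\begin{lemma}\label{lem:pure}
\begin{enumerate}
\item Invariant probability measures on orbits form a pure sequence.
\item Let $|\nu_M|\le e^{CM}$ and $\Lambda>0$. Then $\nu_M$ can be split into at most $\log M$ restrictions to Borel sets, called pieces, such that every sequence of pieces of mass at least $e^{-\Lambda M}$ is pure.
\end{enumerate}
\end{lemma}

\begin{proof}
Each $X_{u_l}$ is a convex function of $W$. By \eqref{eq:Q}, the law of $W$ \emph{given $x$} is therefore a Gaussian measure times a log-concave function. Under such a law, a linear functional is sub-Gaussian with at most its Gaussian variance \cite{BL}. The Gaussian variance of $H_h(x)$ is $2M\|h\|_2^2$.

Put $\ell_x=M^{-1}\E_Q[H_h(x)|x]$. Gaussian integration by parts in \eqref{eq:Q} gives $|\ell_x|\le4\|h\|_2\|\sigma\|_2$. For a Borel set $A$, apply \eqref{eq:jensen} to $f=\pm H_h+\log1_A$:
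\[
\Psi_{\nu|_A}(\sigma\pm h)\le\Psi_\nu(\sigma)+\sup_{x\in A}(\pm\ell_x)+\|h\|_2^2.
\]
On an orbit, $\ell_x$ is constant by invariance. This proves (1).

For (2), fix $\delta>0$ and a finite set $\Sigma$ of pairs $(\sigma,h)$. Partition the sphere into boundedly many cells on which all the corresponding functions $\ell_x$ vary by at most $\delta$. Suppose that a cell $A$ satisfies $\Psi_{\nu|_A}(\sigma)\ge\Psi_\nu(\sigma)-\delta$ for all $(\sigma,h)\in\Sigma$. Then $\nu|_A$ satisfies the purity inequality on $\Sigma$ up to $3\delta$, and we keep it. We also keep the cells of mass less than $e^{-\Lambda M}$.

For every other cell, repeat the construction with $\nu|_A$ in place of $\nu$. Each repetition lowers $\sum_\Sigma\Psi(\sigma)$ by at least $\delta$, and this sum is bounded below for masses at least $e^{-\Lambda M}$. So the number of pieces is bounded independently of $M$. Finally, let $\delta\to0$ and let $\Sigma$ increase to a dense set, both slowly enough.
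\end{proof}

\subsection{Adding a batch of equations}

For a non-decreasing function $\rho:[0,1]\to[0,1]$, define
\[
\frac1{\kappa_\rho(q)}=\frac1\beta+\int_0^1\big(1-\max(q,\rho(u))\big)du,\qquad\psi(\rho)=-\int_0^1\kappa_\rho(q)\,dq.
\]
Then $1/2\le\kappa_\rho\le\beta$, and $\psi$ is Lipschitz in $L^1$.

\begin{lemma}\label{lem:batch}
Let $\nu=\nu_M$ be pure with limit $\Psi$, and let $r$ be the overlap profile at $\sigma^*$. Let $\nu'=e^{-\beta|G'x|^2}\nu$, where $G'$ has $\e M+O(1)$ Gaussian rows. If $\sigma\ge c_1>0$ and $\|\sigma-\sigma^*\|_2\le C_1\sqrt\e$, then
\[
\big|\Psi_{\nu'}(\sigma)-\Psi(\sigma)-\e\psi(r)\big|\le\e\,\omega(\e)
\]
with probability tending to one. Here $\omega(\e)\to0$ as $\e\to0$, and $\omega$ depends only on $\beta,c_1,C_1$.
\end{lemma}

\begin{proof}
By \eqref{eq:jensen} and the Efron--Stein inequality, $\Psi_{\nu'}(\sigma)$ has variance $O(1/M)$. So it suffices to estimate its mean, which we do one row at a time. Let $\nu_j$ be the prior after $j$ rows. Below, $Q$ and $\langle\cdot\rangle$ refer to $(\nu_j,\sigma)$, expectations include these $j$ rows, and all estimates are uniform in $j$.

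\textbf{Step I: linear statistics concentrate.} Let $h=1_I/\sigma$ for an interval $I$, and $\ell=\Psi'(\sigma)h$. Since $\nu_j\le\nu$, inequalities \eqref{eq:union} and \eqref{eq:smooth} give
\[
\X_{\nu_j}\big(H_\sigma+\sqrt\e\,|H_h-M\ell|\big)\le M\big(\Psi(\sigma)+C\e+o(1)\big).
\]
On the other hand, $\E\Psi_{\nu_j}(\sigma)\ge\Psi(\sigma)-\beta\e-o(1)$ by \eqref{eq:jensen}. Apply \eqref{eq:jensen} again, then \eqref{eq:r} and the Lipschitz continuity of $\Psi'$. We obtain
\begin{equation}\label{eq:conc}
\E_Q\Big|\frac{H_h}M-2\int_I\Big(1-\int_w^1r\Big)dw\Big|\le C\sqrt\e+o(1).
\end{equation}

\textbf{Step II: overlaps concentrate.} Fix $u$ and $d$ with $u+2d\le1$, and let $\varphi$ be the sign of $\Gamma_u-r(u)$. Use \eqref{eq:ibp} and \eqref{eq:conc} with $I=[u,u+d]$ and with $I=[u+d,u+2d]$, and subtract. We find that a weighted average of $\E_Q[\varphi(\Gamma_v-r(v))]$ over $v\in[u,u+2d]$ is at most $C\sqrt\e/d^2+o(1)$. Since $\Gamma$ is a submartingale, this yields
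\[
\E_Q|\Gamma_u-r(u)|\le\frac{C\sqrt\e}{d^2}+\E_Q(\Gamma_{u+2d}-\Gamma_u)+r(u+2d)-r(u)+o(1).
\]
Take $d=\e^{1/6}$ and integrate: $\int\E_Q|\Gamma_u-r(u)|\,dm(u)\le C\e^{1/6}+o(1)$.

Next, \eqref{eq:ito} gives
\[
1\ge\E_Q\Gamma_1\ge\frac{2Mc_1^2}{(D+1)^2}\int_0^1\E_Q\|C_u\|_{HS}^2\,du.
\]
For $u\in(u_l,u_{l+1})$, the law of total covariance gives
\[
\E_Q\|C_{u_l}\|_{HS}\le\E_Q\|C_u\|_{HS}+\E_Q(\Gamma_{u_{l+1}}-\Gamma_{u_l}).
\]
Hence $\int\E_Q\|C_u\|_{HS}\,dm=o(1)$. If $x,x'$ are conditionally independent given $\F_u$, the complex overlap $\langle x,x'\rangle$ differs from $\Gamma_u$ by at most $C\|C_u\|_{HS}^{1/2}$ in conditional mean. By (I), two Gibbs samples with separation time $u$ satisfy
\begin{equation}\label{eq:overlap}
\E\big\langle|\langle x,x'\rangle-r(u)|\big\rangle\le C\e^{1/6}+o(1).
\end{equation}

\textbf{Step III: one row.} By (I), a new row $g$ changes $M\E\Psi_{\nu_j}(\sigma)$ by $\E\log\langle e^{-\beta|y|^2}\rangle$, where $y=\langle g,x\rangle$. Compare $y$ with $y_v+y'$. Here $(y_v)$ is an independent complex Gaussian field on the leaves, with covariance $r(u)$ for leaves that separate at time $u$. The Gaussian variable $y'$ has variance $1-r(1)$ and is integrated inside the logarithm.

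First replace $|y|^2$ by $\phi(|y|^2)$, where $\phi$ is smooth, $0\le\phi'\le1$, $\phi(s)=s$ for $s\le R$, and $\phi$ is constant for $s\ge2R$. The function $s-\phi(s)$ is non-decreasing and $e^{-\beta\phi(s)}$ is non-increasing. By the inequalities of Jensen and Chebyshev, the replacement costs at most $\beta\,\E(|y|^2-\phi(|y|^2))$ in either model. This tends to zero as $R\to\infty$.

For the truncated potential, interpolate between the two Gaussian fields. Their variances agree, and the Gibbs measure is reweighted by a bounded factor. So Gaussian integration by parts bounds the derivative by $C(R)$ times the left side of \eqref{eq:overlap}.

In the comparison model, the recursion consists of explicit Gaussian integrals. A level with variance $s$ and exponent $m$ turns $-\kappa|y|^2$ into
\[
-\frac{|y|^2}{1/\kappa+ms}-\frac1m\log(1+m\kappa s).
\]
The total is $\psi(r)+o(1)$. Sum over the rows, and let $R\to\infty$ slowly as $\e\to0$.
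\end{proof}

\subsection{The Parisi functional}

Let $\rho$ be a smooth increasing diffeomorphism of $[0,1]$, and let $\kappa=\kappa_\rho$. Then $\kappa'/\kappa^2=\rho^{-1}$. So $\rho\mapsto\kappa_\rho$ is a bijection onto
\[
\W_\beta=\{\kappa\in C^\infty[0,1]:\ \kappa>0,\ \kappa(1)=\beta,\ \kappa'(1)=\beta^2,\ \kappa'(0)=0,\ \kappa''>2\kappa'^2/\kappa\}.
\]
This set is convex, and it is open in its affine hull. Put
\[
\tau(u)=\int_0^{\rho(u)}\kappa(q)^2dq,\qquad\sigma^{a,\kappa}=\sqrt{a\tau'},
\]
and define
\begin{align}
J_{\nu,a}(\kappa)&=\Psi_\nu(\sigma^{a,\kappa})+a\int_0^1\Big(\frac{\kappa^2}\beta-\kappa\Big)dq-a\beta\label{eq:J1}\\
&=\Psi_\nu(\sigma^{a,\kappa})-a\tau(1)+a\int_0^1\tau\rho\,du+a\psi(\rho).\label{eq:J2}
\end{align}
The two expressions agree by Fubini's theorem and an integration by parts. We write $J_a$ for the same functional built from a pure limit $\Psi$.

\begin{proposition}\label{prop:parisi}
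For every pure sequence, $F_\alpha(\nu_M)-\inf_{\W_\beta}J_{\nu_M,\alpha}\to0$.
\end{proposition}

The proof is in Section \ref{sub:ind}. We prepare it with two properties of $J$.

In \eqref{eq:control}, replace $m(u)$ by $u$ and make the time change $q=\rho(u)$. Uniformly in $\kappa$,
\begin{equation}\label{eq:linear}
\Psi_\nu(\sigma^{a,\kappa})=\sup_\pi\E\Big[2\sqrt a\Big(\int\kappa\,dW\Big)\cdot\bar\pi+a\int_0^1\big|\E[\bar\pi|\F_q]\big|^2d\kappa-\frac{\mathrm{KL}(\pi|\nu)}M\Big]+o(1).
\end{equation}
The expression in brackets is affine in $\kappa$. Therefore
\begin{equation}\label{eq:convex}
\kappa\mapsto J_a(\kappa)-\frac a\beta\|\kappa\|_2^2\quad\text{is convex.}
\end{equation}

Second, by \eqref{eq:ibp}, a variation $\dot\tau$ changes $\Psi_\nu-a\tau(1)$ at the rate $-a\int\dot\tau\,\E_Q\Gamma\,dm$. So $J_{\nu,a}$ is $C$-Lipschitz in $\rho\in L^1$, up to a uniform $o(1)$. In particular, infima over $\W_\beta$ pass to the limit.

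We shall minimize over a polytope, with the convex penalty $P(\kappa)=\|\kappa''\|_\infty$.

\begin{lemma}\label{lem:min}
Given $a_0>0$ and $\eta\in(0,1)$, there are $\iota>0$ and a finite-dimensional polytope $\mathcal P\subset\W_\beta$ with the following property. For every pure limit and every $a\in[a_0,\alpha]$, the minimizer $\kappa^*=\kappa_\rho$ of $J_a+\iota P$ on $\mathcal P$ satisfies
\[
J_a(\kappa^*)+\iota P(\kappa^*)\le\inf_{\W_\beta}J_a+C\eta,\qquad\|r-\rho\|_2\le\eta,
\]
where $r$ is the overlap profile at $\sigma^{a,\kappa^*}$.
\end{lemma}

\begin{proof}
We use the identity
\begin{equation}\label{eq:second}
\kappa''(\rho(u))=\frac{\kappa(\rho(u))^2}{\rho'(u)}+2u^2\kappa(\rho(u))^3.
\end{equation}
Replacing $\rho$ by $(1-\sqrt\iota)\rho+\sqrt\iota\,u$ shows that $\inf(J_a+\iota P)\le\inf J_a+C\sqrt\iota$.

Let $0<\gamma\le\sqrt\iota$. Cover the non-decreasing functions by finitely many small $L^1$-balls, and choose in each ball a diffeomorphism with nearly minimal $P$. Let $\mathcal P$ be the convex hull of the corresponding weights. If the balls are small enough, the minimum of $J_a+\iota P$ on $\mathcal P$ is within $\gamma$ of its infimum on $\W_\beta$, for all pure limits and all $a$. This gives the first assertion when $\iota\le\eta^2$, and also $\iota P(\kappa^*)\le C\sqrt\iota$.

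Suppose that $\|r-\rho\|_2>\eta$. For $\delta\le\eta/2$, choose a smooth non-decreasing $\tilde\rho$ from $0$ to $1$ with $\|\tilde\rho-r\|_2\le\delta$ and $\|\tilde\rho'\|_\infty\le C(\delta)$. Put $f=\tilde\rho-\rho$ and $\rho_\theta=\rho+\theta f$. Dots denote derivatives at $\theta=0$. With $\kappa=\kappa^*$ and $A(q)=\int1_{\{\rho>q\}}f\,du$, we have $\dot\kappa=\kappa^2A$, and hence
\[
\dot\psi=-\int\tau f,\qquad\dot\tau(u)=\kappa(\rho(u))^2f(u)+2\int_0^{\rho(u)}\kappa^3A\,dq.
\]
It follows that
\[
\int\dot\tau f\,du=\int\kappa(\rho)^2f^2du+2\int\kappa^3A^2dq\ge\frac14\|f\|_2^2\ge\frac{\eta^2}{16}.
\]
By \eqref{eq:r} and \eqref{eq:J2},
\[
\dot J_a=a\int\dot\tau\,(\rho-r)\le-a\Big(\frac{\eta^2}{16}-C\delta\Big).
\]
Fix $\delta$ so small that this is at most $-c_0$, where $c_0=a_0\eta^2/32$.

For small $\theta>0$, \eqref{eq:second} gives $P(\kappa_{\rho_\theta})\le(1+C\theta)P(\kappa^*)$. So the penalty term grows by at most $C\sqrt\iota\,\theta$. Fix $\iota$ so that this is at most $c_0\theta/2$.

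Again by \eqref{eq:second}, $\rho'\ge1/(4P(\kappa^*))$. Thus for $\theta\le1/2$, the first two derivatives of $\theta\mapsto\sigma^{a,\kappa_{\rho_\theta}}$ are bounded in $L^2$ in terms of $\delta$ and $\iota$. By \eqref{eq:smooth}, the functional $J_a+\iota P$ changes by at most $-c_0\theta/2+C(\delta,\iota)\theta^2$. For suitable $\theta$, it decreases by an amount that does not depend on $\gamma$. This is a contradiction once $\gamma$ is smaller than that amount.
\end{proof}

\subsection{Proof of Proposition \ref{prop:parisi}}\label{sub:ind}

Fix $a_0$ and $\eta$, and take $\iota$ and $\mathcal P$ from Lemma \ref{lem:min}. Put
\[
S_a(\nu)=\min_{\mathcal P}(J_{\nu,a}+\iota P),\qquad e(a)=\sup\ \limsup_M|F_a(\nu_M)-S_a(\nu_M)|,
\]
where the supremum is over all pure sequences. Both $F_a$ and $J_{\nu,a}$ are within $Ca$ of $M^{-1}\log|\nu|$, and $\iota\min_{\mathcal P}P\le C\eta$. So $e(a_0)\le C(a_0+\eta)$. We shall prove that, for $a_0+\e\le a\le\alpha$,
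\begin{equation}\label{eq:step}
e(a)\le e(a-\e)+C\eta\e+\e\,\omega(\e).
\end{equation}
Here and below, $\omega(\e)$ denotes a function that tends to zero with $\e$. It may depend on $a_0$ and $\mathcal P$, but not on $a$ or on the priors. Summing \eqref{eq:step}, letting $\e\to0$, and then letting $a_0,\eta\to0$ proves the proposition, by Lemma \ref{lem:min}.

Let $\nu=\nu_M$ be pure, and pass to a subsequence with a limit $\Psi$. Let $\kappa^*=\kappa_\rho$ and $r$ be as in Lemma \ref{lem:min}, and let $S=J_a(\kappa^*)+\iota P(\kappa^*)$. Absorb $\e M+O(1)$ rows into the prior, so that $F_a(\nu)=\E F_{a-\e}(\nu')$.

\textbf{Step I: the new functional near $\kappa^*$.} Let $E$ be the linear space parallel to the affine hull of $\mathcal P$. On a neighborhood of $\mathcal P$ in that hull, the map $(a,\kappa)\mapsto\sigma^{a,\kappa}\in L^2$ is smooth, and $\sigma^{a,\kappa}$ is bounded below. By \eqref{eq:smooth}, there is $C_2$, depending on $a_0$ and $\mathcal P$, such that
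\begin{equation}\label{eq:C11}
J_a(\kappa^*+h)\le J_a(\kappa^*)+J_a'(\kappa^*)h+C_2\|h\|_2^2\qquad\text{for small }h\in E.
\end{equation}
By \eqref{eq:r} and \eqref{eq:J2}, $\partial_aJ_a(\kappa^*)=\psi(\rho)+\int\tau(\rho-r)$. Put
\[
\Theta=\psi(r)-\psi(\rho)+\int\tau(r-\rho),\qquad\text{so that}\quad|\Theta|\le C\eta.
\]
Lemma \ref{lem:batch} and equicontinuity show that, with probability tending to one,
\begin{equation}\label{eq:local}
\big|J_{\nu',a-\e}(\kappa^*+h)-J_a(\kappa^*+h)-\e\Theta\big|\le w\qquad\text{for all }h\in E,\ \|h\|_2\le\sqrt\e,
\end{equation}
where $w=\e\,\omega(\e)\le\e$. We may add the event $|\nu'|\ge e^{-CM}|\nu|$. The complement of these events contributes $o(1)$ to $\E F_{a-\e}(\nu')$, because $F_{a-\e}(\nu')$ is bounded in $L^2$.

It therefore suffices to compare $F_{a-\e}(\nu')$ with $S$ along an arbitrary sequence of realizations in these events. Split $\nu'$ into pieces $\nu^i$ by Lemma \ref{lem:pure}. By the variance bound and by \eqref{eq:union},
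\[
F_{a-\e}(\nu')=\max_iF_{a-\e}(\nu^i)+o(1),\qquad J_{\nu',a-\e}(\kappa)=\max_iJ_{\nu^i,a-\e}(\kappa)+o(1).
\]
If $\Lambda$ is large, pieces of mass less than $e^{-\Lambda M}$ do not attain these maxima. So the maximizing pieces are pure.

\textbf{Step II: upper bound.} Every piece satisfies
\[
S_{a-\e}(\nu^i)\le J_{\nu',a-\e}(\kappa^*)+\iota P(\kappa^*)\le S+\e\Theta+w.
\]
Hence $F_{a-\e}(\nu')\le S+\e\Theta+w+e(a-\e)+o(1)$.

\textbf{Step III: lower bound.} Choose the piece that maximizes $J_{\nu^i,a-\e}(\kappa^*)$. Let $\hat J$ be the limit of its functional along a subsequence. Then $\hat J(\kappa^*)\ge J_a(\kappa^*)+\e\Theta-w$. The piece is dominated by $\nu'$, so $\hat J$ obeys the upper bound in \eqref{eq:local}.

Let $\kappa=\kappa^*+h\in\mathcal P$ with $h\ne0$, and put $\theta=\sqrt w/\|h\|_2$. By \eqref{eq:convex}, and then by \eqref{eq:C11} and \eqref{eq:local},
\begin{align*}
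\hat J(\kappa)-\hat J(\kappa^*)&\ge\frac{\hat J(\kappa^*)-\hat J(\kappa^*-\theta h)}\theta+\frac{a_0}\beta\|h\|_2^2\\
&\ge J_a'(\kappa^*)h-(C_2+2)\sqrt w\,\|h\|_2+\frac{a_0}\beta\|h\|_2^2\ \ge\ J_a'(\kappa^*)h-C_3w,
\end{align*}
where $C_3=\beta(C_2+2)^2/(4a_0)$. The minimality of $\kappa^*$ and the convexity of $P$ give
\[
J_a'(\kappa^*)h+\iota P(\kappa)-\iota P(\kappa^*)\ge0.
\]
Thus $\min_{\mathcal P}(\hat J+\iota P)\ge S+\e\Theta-(C_3+1)w$. Since the chosen piece is pure,
\[
F_{a-\e}(\nu')\ge S+\e\Theta-(C_3+1)w-e(a-\e)-o(1).
\]
Together with Step II, this proves \eqref{eq:step}. \qed

\subsection{Zero temperature: proof of Theorem \ref{thm:orbit}}\label{sub:zero}

From now on, constants do not depend on $\beta$. Let $\nu$ be the invariant probability measure on $T=T_M$. It is pure by Lemma \ref{lem:pure}. The set $T$ is covered by $(3\beta)^{2M}$ balls of radius $1/\beta$ centered in $T$. By invariance, each such ball has measure at least $(3\beta)^{-2M}$.

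Let $G$ be a Gaussian matrix with kernel $V_M$, and put $\mathcal E_M=M^{-1}\E\min_T|Gx|^2$. Since $\E\|G\|_{op}^2=O(M)$, integrating over a ball around a minimizer gives
\[
F_\alpha(\nu)=-\beta\,\mathcal E_M+O(\log\beta)+o(1).
\]
In \eqref{eq:linear}, we may take $\pi$ to be $\nu$ conditioned on the ball around any $T$-valued variable $x$. Conversely, $\mathrm{KL}\ge0$, and by convexity the supremum in \eqref{eq:PhiT} is unchanged when $T$ is replaced by $\conv T$. Therefore
\[
\Psi_\nu(\sigma^{\alpha,\kappa})=\alpha\beta\,\Phi_{\kappa/\beta}(T)+O(\log\beta)+o(1).
\]
The set $\W_\beta/\beta$ is precompact in the uniform norm, and the functions $\Delta_{T_M}$ are equicontinuous. Proposition \ref{prop:parisi} and \eqref{eq:J1} now give
\begin{equation}\label{eq:zero}
\limsup_M\Big|\frac{\mathcal E_M}\alpha-\sup_{\kappa\in\W_\beta/\beta}\big(\Delta(\kappa)-\|\kappa\|_2^2\big)\Big|\le\frac{C\log\beta}\beta.
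\end{equation}
If $\Delta\le0$ on $\W$, it follows that $\mathcal E_M\to0$.

Suppose instead that $\Delta(\kappa)>0$ for some $\kappa\in\W$. After rescaling, we may assume that $\kappa(1)<1$ and $\Delta(\kappa)>\|\kappa\|_2^2$. The weight
\[
\kappa_\beta(q)=\max\Big\{\kappa(q),\frac1{1+\beta(1-q)}\Big\}
\]
lies in the uniform closure of $\W_\beta/\beta$. It dominates $\kappa$, and converges to $\kappa$ in $L^2$ as $\beta\to\infty$. For a unit vector $x$ and $r(q)=\E|x_q|^2$, we have
\[
\kappa(1)-\int r\,d\kappa=\kappa(0)r(0)+\int\kappa\,dr,
\]
which is monotone in $\kappa$. Hence $\Delta(\kappa_\beta)\ge\Delta(\kappa)-2\alpha^{-1/2}\|\kappa_\beta-\kappa\|_2$. So the supremum in \eqref{eq:zero} stays bounded away from zero as $\beta\to\infty$, and $\liminf\mathcal E_M>0$.

Finally, with probability tending to one, all singular values of $G/\sqrt M$ lie in the interval $[1-\sqrt\alpha-o(1),\,1+\sqrt\alpha+o(1)]$. On this event, $|Gx|/\sqrt M$ is comparable to $\dist(x,V_M)$ for all $x$. The theorem follows by uniform integrability. \qed

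\section{Asymptotic behaviour of the set of singular values}\label{sec:main}

The limiting set is
\begin{equation}\label{eq:K}
K_{c,t}=\Big\{\mu\in\mathcal M:\ \forall\kappa\in\W,\ \ \Phi_\kappa(\mu)\ge m_2(\mu)\kappa(1)+(1-m_2(\mu))\kappa(0)+\int_0^1\kappa\Big\}.
\end{equation}
It depends on $c$ through the flow $\mathsf H$, and on $t$ through $\alpha$.

\begin{theorem}\label{thm:main}
Almost surely, the following statements hold.
\begin{enumerate}
\item If $x_n\in V_n$ are unit vectors, then every weak limit point of $(\mu_{x_n})$ lies in $K_{c,t}$.
\item If $y_n\in\C^k\otimes\C^n$ are unit vectors and $\mu_{y_n}\to\mu\in K_{c,t}$, then there are unit vectors $x_n\in V_n$ with $\|\lambda(x_n)-\lambda(y_n)\|_1\to0$.
\end{enumerate}
In particular, $K_{c,t}$ is compact, and $\{\mu_x:x\in V_n,\ |x|=1\}$ converges to $K_{c,t}$ in the Hausdorff metric of $\mathcal M$.
\end{theorem}

\begin{proof}
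Write $V_n=UV_n^0$, with $U$ a Haar unitary matrix and $V_n^0$ fixed. For a unit vector $y$, the quantity $\dist(V_n,O_y)$ is a $1$-Lipschitz function of $U$. So it deviates from its mean by more than $\eta$ with probability at most $2e^{-c'M\eta^2}$ \cite[Chapter 5]{Me}.

By \eqref{eq:mirsky}, the same quantity is $1$-Lipschitz in the unit vector $\sqrt{\lambda(y)}\in\R^k$. These vectors admit an $\eta$-net of size $(3/\eta)^k=e^{o(M)}$. By the Borel--Cantelli lemma, almost surely,
\begin{equation}\label{eq:unif}
\sup_{|y|=1}\big|\dist(V_n,O_y)-\E\dist(V_n,O_y)\big|\longrightarrow0.
\end{equation}

Let $(y_n)$ be any deterministic sequence of unit vectors, possibly indexed by a subsequence, with $\mu_{y_n}\to\mu$. By Proposition \ref{prop:limit}, $\Delta_{O_{y_n}}(\kappa)$ converges for every $\kappa$, and the limit is non-positive on $\W$ exactly when $\mu\in K_{c,t}$. By Theorem \ref{thm:orbit}, $\E\dist(V_n,O_{y_n})$ tends to zero if $\mu\in K_{c,t}$, and is bounded away from zero otherwise. On the event \eqref{eq:unif}, the same alternative holds for $\dist(V_n,O_{y_n})$, simultaneously for all sequences.

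This proves (1), since $\dist(V_n,O_{x_n})=0$. For (2), normalize a point of $V_n$ nearest to $O_{y_n}$. Then use \eqref{eq:mirsky} and the inequality $\|\lambda-\lambda'\|_1\le2\|\sqrt\lambda-\sqrt{\lambda'}\|_2$.

Every $\mu\in\mathcal M$ is a limit of distributions of unit vectors, as one sees by placing the weight $1-m_2(\mu)$ on a single Schmidt coefficient. So (1) and (2) say that the upper and lower limits of the random sets both equal $K_{c,t}$. The last assertion follows from the compactness of $\mathcal M$.
\end{proof}

\section{Properties of the limiting set}\label{sec:prop}

\subsection{Preliminary observations}

For a constant weight, no displacement is allowed in Definition \ref{def:Phi}. The corresponding inequality in \eqref{eq:K} is
\begin{equation}\label{eq:gordon}
\langle\mu,\mathsf H_1\delta_0\rangle\ge\sqrt{1-t}.
\end{equation}
This is Gordon's condition. By the Cauchy--Schwarz inequality, it implies $1-m_2(\mu)\le t$, with equality only for $\mu=\mathsf H_{1-t}\delta_0$. In particular $\delta_0\notin K_{c,t}$.

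The other weights cannot be dispensed with. For $c=1$ and $\mu=\delta_1$, condition \eqref{eq:gordon} only requires $t\ge1-(8/3\pi)^2\approx0.28$, whereas the true threshold is $1/2$, as we now show.

\subsection{Flat spectra}

For $0<\varrho\le1$, put $\mu_\varrho=(1-\varrho)\delta_0+\varrho\,\delta_{1/\sqrt\varrho}$. This is the limiting distribution of a maximally entangled vector of Schmidt rank $j\sim\varrho k$.

\begin{theorem}\label{thm:flat}
The measure $\mu_\varrho$ belongs to $K_{c,t}$ if and only if
\[
1-t\le\varrho(1+c)-\tfrac32c\varrho^2.
\]
In particular, $\delta_1\in K_{c,t}$ if and only if $t\ge c/2$.
\end{theorem}

\begin{proof}
Let $T$ be the orbit of such a vector. Its real dimension is $d=2j(k+n)-3j^2$, and $d/(2M)$ tends to the right side of the stated inequality, which we call $\alpha_*$.

Suppose that $\alpha\le\alpha_*$. The Laplace--Beltrami operator of $T$, applied to the position vector $x$, gives a normal vector fixed by the stabilizer of $x$. The only fixed vectors are the complex multiples of $x$, and $ix$ is tangent. So this vector is $-d\cdot x$.

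Fix $\delta>0$. Start from a deterministic $x_\delta\in\sqrt\delta\,T$, and solve
\[
dx_q=\sqrt{2M/d}\ \Pi_{x_q}\,dW_q,\qquad\delta\le q\le1,
\]
where $\Pi_x$ projects onto the tangent space of the orbit of $x$. This construction is in the spirit of Subag's descent on the sphere \cite{Su}. By It\^o's formula and the previous paragraph, $x_q$ is a martingale with $x_q\in\sqrt q\,T$. Insert $x=x_1$ in \eqref{eq:PhiT} and let $\delta\to0$:
\[
\Phi_\kappa(T)\ge2\sqrt{\frac d{2M\alpha}}\int_0^1\kappa+\int_0^1q\,d\kappa(q).
\]
Thus $\Delta_T(\kappa)\le2\big(1-\sqrt{d/(2M\alpha)}\big)\int\kappa$. The limit is non-positive, so $\mu_\varrho\in K_{c,t}$ by Proposition \ref{prop:limit}.

Suppose now that $\alpha>\alpha_*$. A point of $T$ is determined by two $j$-dimensional subspaces and an element of $\mathcal U(j)$. The operator-norm covering estimates for Grassmannians and unitary groups \cite[Chapter 5]{AS} therefore give an $\eta$-net of $T$ of size $(C/\eta)^d$. For a fixed unit vector $x$, the variable $\dist(x,V_n)^2$ has the law $\mathrm{Beta}(M-N,N)$. So $\dist(x,V_n)\le2\eta$ with probability at most $2^M(2\eta)^{2(M-N)}$. For small $\eta$, a union bound shows that $\dist(V_n,T)>\eta$ with probability tending to one. By Theorem \ref{thm:main}, $\mu_\varrho\notin K_{c,t}$.
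\end{proof}

\subsection{Entropies and low-rank recovery}

Let $S_p(x)=(1-p)^{-1}\log\sum_i\lambda_i(x)^p$. The minimum of $S_p$ over the unit vectors of $V_n$ is the minimum output R\'enyi entropy of the associated quantum channel. For $\mu\ne\delta_0$, let $\varrho(\mu)$ be the unique number with $\int_0^{\varrho(\mu)}\mu^\downarrow=\frac12\int_0^1\mu^\downarrow$.

\begin{corollary}\label{cor:appl}
Almost surely, the following statements hold.
\begin{enumerate}
\item For $0<p<1$,
\[
\min_{x\in V_n,\ |x|=1}S_p(x)-\log k\ \longrightarrow\ \frac1{1-p}\log\min_{\mu\in K_{c,t}}\int s^{2p}\,d\mu(s).
\]
\item Let $\mathcal A_n$ consist of $\sim(1-t)kn$ independent complex Gaussian linear measurements of a $k\times n$ matrix. Let $j_n$ be the largest $j$ such that every matrix $x$ of rank at most $j$ is the unique minimizer of the nuclear norm on $\{y:\mathcal A_ny=\mathcal A_nx\}$. Then
\[
\frac{j_n}k\ \longrightarrow\ \min_{\mu\in K_{c,t}}\varrho(\mu).
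\]
\end{enumerate}
\end{corollary}

\begin{proof}
We have $S_p(x)=\log k+(1-p)^{-1}\log\int s^{2p}d\mu_x$. The integral is continuous on $\mathcal M$ for $p<1$, and it is positive on $K_{c,t}$. So (1) follows from Theorem \ref{thm:main}.

For (2), the kernel of $\mathcal A_n$ has the law of $V_n$. Uniform recovery at rank $j$ holds if and only if, for every non-zero $x$ in the kernel, the $j$ largest singular values have a smaller sum than the remaining ones \cite{OH}. This condition reads $j/k<\varrho(\mu_x)$. Since $\varrho$ is continuous on $\mathcal M\setminus\{\delta_0\}$, Theorem \ref{thm:main} applies.
\end{proof}

\end{document}
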